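\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}

\title[The critical field for Stark operators]{The critical field for Stark operators with ergodic measure-valued potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a sharp spectral transition for one-dimensional Stark operators whose potential is an ergodic, translation bounded measure with point masses. The critical field is one half of the mean sum of the squared point masses per unit length. No independence or mixing is assumed, and the results hold for almost every field. Above the critical field, the operator on the line has purely singular continuous spectrum. Below it, the spectrum is pure point once almost any single point interaction is added. On almost every half-line, the Dirichlet operator itself passes from pure point spectrum to singular continuous spectrum of explicit Hausdorff dimension. This covers the periodic Kronig--Penney model, for which a transition was predicted by Ao in 1990.
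\end{abstract}

\maketitle

\section{Introduction}

Stark operators
\begin{equation}\label{eq:stark}
 -\frac{d^2}{dx^2} - Fx + \chi
\end{equation}
describe an electron in a one-dimensional solid which is exposed to a constant electric field $F>0$. If the potential $\chi$ is sufficiently regular, then the absolutely continuous spectrum fills the real line, whether $\chi$ is periodic or random (see e.g.\ \cite{bcdssw}, \cite{ck}, \cite{pe1}). A periodic array of $\delta'$ interactions, on the other hand, leaves no absolutely continuous spectrum \cite{ael}, \cite{ex}. The borderline is formed by potentials which are measures. Their Weyl--Titchmarsh--Kodaira theory is contained in the work of Eckhardt and Teschl \cite{et} (see also \cite{bare}), and the principal example is the Kronig--Penney model
\begin{equation}\label{eq:kp}
 \chi = \alpha \sum_{n\in\Z} \delta_n, \qquad \alpha\in\R\backslash\{0\}.
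\end{equation}

The spectral type of \eqref{eq:stark}, \eqref{eq:kp} has been debated for fifty years. Berezhkovskii and Ovchinnikov \cite{bo} argued that there is localization at every field. Ao \cite{ao} predicted a transition governed by the size of $F/\alpha^2$, except at certain resonant fields, and Buslaev \cite{bu} identified these heuristically as the rational multiples of $\pi^2$. Building on techniques of Perelman \cite{pe2}, Frank and Larson \cite{fl} proved that at such fields the spectrum is indeed absolutely continuous outside a discrete set. They left the remaining fields open, and we refer to their paper for a fuller account of the history.

Much more is known if $\alpha$ is replaced by independent random couplings with mean zero and variance $\alpha^2$. Delyon, Simon, and Souillard \cite{dss} found pure point spectrum for weak fields and continuous spectrum for strong ones. Frank and Larson \cite{fl} located the transition at $F=\alpha^2/2$, using the methods of Kiselev, Last, and Simon \cite{kls}; a related model had been solved by Minami \cite{mi}. In all of these proofs the cancellations come from independence.

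We will show that the transition does not require any disorder. Let $\chi$ be an arbitrary ergodic, translation bounded measure (see Hypothesis~\ref{hyp}) and suppose that
\begin{equation}\label{eq:Fc}
 F_c = \frac{1}{2}\, \EE \sum_{0\le x<1} \chi(\{x\})^2
\end{equation}
is positive. Then, almost surely, the following holds for almost every $F>0$ (Theorems~\ref{thm:growth} and~\ref{thm:main}).
\begin{enumerate}
\item For almost every energy there are solutions whose mean square size is that of $x^{-1/4\pm F_c/(4F)+o(1)}$ as $x\to\infty$.
\item If $F>F_c$, then the operator on the line has purely singular continuous spectrum. So does the Dirichlet operator on $(a,\infty)$ for almost every $a$, and its spectral measure has exact Hausdorff dimension $1-F_c/F$.
\item If $F<F_c$, then the Dirichlet operator on $(a,\infty)$ has dense pure point spectrum for almost every $a$. So does the operator on the line with potential $\chi+\kappa\delta_0$ for almost every $\kappa$.
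\end{enumerate}
Thus the critical field depends neither on the correlations of the potential nor on its continuous part. Periodic, almost periodic, quasicrystalline and Bernoulli arrays are all included, and for \eqref{eq:kp} we obtain $F_c=\alpha^2/2$. By \cite{fl}, an exceptional set of fields cannot be avoided. We also point out what is not proved here: for $F<F_c$ and the operator on the whole line with $\kappa=0$, our arguments show that the spectrum is singular, but not that it is pure point.

Our substitute for independence is analyticity in two variables. If the pair $(F,E)$ of field and energy is moved in the imaginary direction $\I(1,-y)$, then $\im(E+Fx)$ changes sign precisely at $x=y$. Hence the reflection coefficient of the medium to the right of $y$ and the complex conjugate of the one to the left both remain bounded and analytic. Shifting contours then shows that they are almost uncorrelated. We use this twice. In Section~\ref{sec:growth} it gives a variance bound with respect to Lebesgue measure. In Section~\ref{sec:noev} it gives the mean decay rate of generalized eigenfunctions with respect to the singular spectral measure itself, which excludes eigenvalues without any variation of boundary conditions.

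The passage from solutions to spectra follows established lines. We use Pr\"ufer variables as in \cite{kls}, \cite{fl}, an approximation of spectral measures going back to Carmona \cite{ca}, spectral averaging \cite{sw}, the Jitomirskaya--Last inequality \cite{jl}, and Naboko's weak type estimate in the form given in \cite{aenss}.

\section{Notation}

For $y\le x$, the symbol $\int_y^x$ stands for the integral over $[y,x)$. Functions of locally bounded variation, in particular derivatives of solutions, are taken to be left-continuous, and $f(x+)$ is the right-hand limit. The complex conjugate of $z$ is $z^*$. We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. A quantity is $O(x^{-\infty})$ if it is $O(x^{-p})$ for every $p$. Positive constants $c$, $C$ may change from line to line.

\begin{hypothesis}\label{hyp}
Let $(T_x)_{x\in\R}$ be a measurable, measure preserving, ergodic flow on a probability space $\Omega$ with expectation $\EE$. The real Borel measures $\chi_\omega$ on $\R$ depend measurably on $\omega\in\Omega$, and there is a constant $K$ such that
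\begin{equation}\label{eq:K}
 \chi_{T_x\omega} = \chi_\omega(\,\cdot+x) \quad\text{and}\quad |\chi_\omega|([x,x+1])\le K, \qquad x\in\R,~\omega\in\Omega.
\end{equation}
\end{hypothesis}

We assume this from now on and usually suppress $\omega$. With $F_c$ as in \eqref{eq:Fc} and $\ell\in\{\frac18,\frac19,\dots\}$ we set
\[
 \gamma=\frac{F_c}{F}, \qquad \chi_2=\sum_{x\in\R}\chi(\{x\})^2\delta_x, \qquad p_\ell(x)=|\chi|(\{t \,|\, 0<|t-x|\le2\ell\}).
\]
By dominated convergence, $\beta_\ell=\EE\int_0^1p_\ell\,d|\chi|$ tends to zero with $\ell$. The ergodic theorem and an integration by parts show that almost surely, for all $\ell$,
\begin{equation}\label{eq:typ}
 \lim_{X\to\infty}\frac{1}{\log X}\int_1^X\frac{d\chi_2(x)}{x}=2F_c, \qquad
 \lim_{X\to\infty}\frac{1}{\log X}\int_1^X\frac{p_\ell(x)}{x}\,d|\chi|(x)=\beta_\ell.
\end{equation}
We call $\omega$ typical if this holds. The set of typical $\omega$ is invariant under the flow.

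\section{Stark equations with measure-valued potentials}\label{sec:eq}

In this section only the bound in \eqref{eq:K} is used. For complex $F$ and $E$ we consider
\begin{equation}\label{eq:de}
 -f''+\chi f=qf, \qquad q(x)=E+Fx,
\end{equation}
which means that $f$ is locally absolutely continuous with $df'=f\,d\chi-qf\,dx$. Initial value problems have unique solutions, which are entire in $F$ and $E$, and the Wronskian $W(f,\tilde f)=f\tilde f'-f'\tilde f$ of two solutions is constant \cite[Section~3 and Appendix~A]{et}. Since $\chi$ is real, the flux $J_f=-\im(f'f^*)$ satisfies
\begin{equation}\label{eq:flux}
 J_f(x)-J_f(y)=\int_y^x\im(q)\,|f|^2dt.
\end{equation}

Let $q_0$ be a large constant. We call a point $x$ admissible if $\re q(x)\ge q_0$ and $0\le\im q(x)\le\re q(x)$. With the principal branch $k=\sqrt q$ we introduce
\[
 A_f=kf+\I f', \qquad B_f=\frac{kf-\I f'}{kf+\I f'}, \qquad \Gamma_f=\frac{kf+\I f'}{kf-\I f'}, \qquad R_f^2=|k||f|^2+\frac{|f'|^2}{|k|},
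\]
as well as $e(y,x)=\exp(2\I\int_y^xk\,dt)$. The functions $B_f$ and $\Gamma_f$ play the role of left and right reflection coefficients. In the next two lemmas, $q_0$ and all other constants depend only on $K$ and on a bound for $|F|$.

\begin{lemma}\label{lem:ric}
Suppose that all points of $[y,x]$ are admissible and let $f$, $\tilde f$ be non-trivial solutions. If their fluxes are non-negative at $y$, then $B=B_f$ satisfies $|B|\le4$ on $[y,x]$ and
\begin{align}\label{eq:ric}
\begin{split}
 B(x)=e(y,x)B(y)&+\int_y^x e(t,x)\frac{F}{4k^2}(1-B^2)\,dt\\
 &-\int_y^x e(t,x)\frac{\I}{2k}(1+B(t))(1+B(t+))\,d\chi(t),
\end{split}\\ \label{eq:diff}
 |B_f(x)-B_{\tilde f}(x)|&\le|B_f(y)-B_{\tilde f}(y)|\,|e(y,x)|\exp\biggl(C\int_y^x\frac{d|\chi|+dt}{|k|}\biggr).
\end{align}
If their fluxes are non-positive at $x$, then $\Gamma=\Gamma_f$ satisfies $|\Gamma|\le4$ on $[y,x]$ and
\begin{align}\label{eq:ric2}
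\begin{split}
 \Gamma(y)=e(y,x)\Gamma(x)&-\int_y^x e(y,t)\frac{F}{4k^2}(1-\Gamma^2)\,dt\\
 &-\int_y^x e(y,t)\frac{\I}{2k}(1+\Gamma(t))(1+\Gamma(t+))\,d\chi(t),
\end{split}\\ \label{eq:diff2}
 |\Gamma_f(y)-\Gamma_{\tilde f}(y)|&\le|\Gamma_f(x)-\Gamma_{\tilde f}(x)|\,|e(y,x)|\exp\biggl(C\int_y^x\frac{d|\chi|+dt}{|k|}\biggr).
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:flux} we have $J_f\ge0$ on $[y,x]$ and hence $\re(A_ff^*)\ge\re(k)|f|^2$. Thus $A_f$ does not vanish and $|1+B|=|2kf/A_f|\le2|k|/\re k\le3$. The differential equation gives
\begin{equation}\label{eq:dA}
 d(kf\pm\I f')=\mp\I k(kf\pm\I f')\,dt+f\,(k'dt\pm\I\,d\chi),
\end{equation}
and the quotient rule yields
\[
 dB=2\I kB\,dt+\frac{k'}{2k}(1-B^2)\,dt-\frac{\I}{2k}(1+B(t))(1+B(t+))\,d\chi.
\]
This is \eqref{eq:ric} because $2kk'=F$. For large $q_0$ it also shows that $D=B_f-B_{\tilde f}$ obeys $|D(t+)|\le2|D(t)|$. Now subtract the two integral equations and apply Gronwall's lemma \cite[Lemma~A.1]{et} to $|D/e(y,\cdot\,)|$ to get \eqref{eq:diff}. The second part follows in the same way, with $k$ replaced by $-k$ and the direction of integration reversed.
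\end{proof}

\begin{lemma}\label{lem:loc}
If $\re q\ge q_0$ and $|\im q|\le1$ on $[x,x+1]$, then every solution satisfies
\[
 R_f(t)^2\asymp|k(x)|\int_x^{x+1}|f|^2ds, \qquad t\in[x,x+1].
\]
\end{lemma}

\begin{proof}
The claim is elementary for the solution $f_0$ of $-f_0''=k(x)^2f_0$ with the same initial values at $x$, since $\re k(x)$ is large and $|\im k(x)|\le1$. Variation of constants shows that $R_{f-f_0}\lesssim R_f(x)/|k(x)|$ on $[x,x+1]$.
\end{proof}

We turn to the classically forbidden region near $-\infty$.

\begin{lemma}\label{lem:phi}
If $\re F>0$, then up to scalar multiples there is exactly one non-trivial solution $\phi$ which is square integrable near $-\infty$. Locally in $(F,E)$ it can be chosen analytic, both pointwise (together with $\phi'$) and with values in $L^2((-\infty,0);(1+|x|)dx)$. Moreover,
\begin{equation}\label{eq:Jphi}
 J_\phi(x)=\int_{-\infty}^x\im(q)\,|\phi|^2dt.
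\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be the Hilbert space of all $f\in H^1(-\infty,-L)$ with $\int|x||f|^2dx<\infty$. Since $\int|f|^2d|\chi|\le\frac12\|f'\|^2+C\|f\|^2$, the form
\[
 \mathfrak t(f,h)=\int_{-\infty}^{-L}(f'h'^*-qfh^*)\,dx+\int_{-\infty}^{-L}fh^*d\chi
\]
is bounded and coercive on $V$ if $L$ is large, locally uniformly in $(F,E)$. The Lax--Milgram lemma provides a $\phi\in V$ with $\mathfrak t(\phi,h)=h(-L)^*$ for all $h\in V$, and $\phi$ depends analytically on $(F,E)$. It is a solution with $\phi'(-L)=1$.

If $f$ is any square integrable solution and $h$ is a real cutoff function with compact support in $(-\infty,-L)$, then $\re\mathfrak t(hf,hf)=\int h'^2|f|^2dx$. Hence $f\in V$, and coercivity gives $f=f'(-L)\phi$. Finally, \eqref{eq:Jphi} follows from \eqref{eq:flux} because $J_\phi$ is integrable near $-\infty$.
\end{proof}

\begin{lemma}\label{lem:J}
For each compact set $\mathcal K\subset(0,\infty)\times\R$ there is a $c_0>0$ with the following property. At the parameters $(F+\I s\tau,E+\I\tau)$, where $(F,E)\in\mathcal K$, $0<\tau\le1$ and $-c_0\le s\le c_0$, we have $J_\phi(0)>0$ and
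\[
 |\phi(0)|^2\lesssim\tau^{-1}J_\phi(0).
\]
If in addition $s\le0\le y$ and $1+sy\ge\frac12$, then
\[
 |\phi(0)|^2\lesssim\tau^{-1}\E^{-c\tau\sqrt y}J_\phi(y).
\]
\end{lemma}

\begin{proof}
Here $\im q(t)=\tau(1+st)$. By Lemma~\ref{lem:phi} and compactness,
\[
 |\phi(0)|^2+\int_{-\infty}^0|t||\phi|^2dt\lesssim\int_{-\infty}^0|\phi|^2dt
\]
for $|s|\le1$. So the first claim follows from \eqref{eq:Jphi} if $c_0$ is small. Under the additional assumptions we have $\tau/2\le\im q\le1$ on $[0,y]$, and $J_\phi$ increases there. Since $J_\phi\le R_\phi^2$, Lemma~\ref{lem:loc} and \eqref{eq:flux} give $J_\phi(t+1)\ge(1+c\tau t^{-1/2})J_\phi(t)$ for $C\le t\le y-1$. It remains to iterate this inequality.
\end{proof}

For $F>0$, the last two lemmas show that \eqref{eq:stark} is in the limit-point case at both endpoints. We denote the resulting self-adjoint operator in $L^2(\R)$ by $S$, the one with potential $\chi+\kappa\delta_0$ by $S^\kappa$, and the one in $L^2(a,\infty)$ with a Dirichlet condition at $a$ by $S_a$.

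The space $V$ above is compactly embedded in $L^2$, so that the spectrum near $-\infty$ is discrete. Hence \cite[Sections~8--10]{et} applies to each of these operators and provides the following. There are real entire solutions $\theta_z$, $v_z$ of \eqref{eq:de} with $E=z$ and $W(\theta_z,v_z)=1$, where $v_z$ satisfies the condition at the left endpoint. For $S$ we write $v_z=\phi_z$. The Weyl function $m$ is defined by requiring that $\psi_z=\theta_z+m(z)v_z$ is square integrable near $\infty$, and the Green function is $G_z(x,y)=v_z(x)\psi_z(y)$ for $x\le y$. The transform $f\mapsto\int v_\lambda f\,dx$ maps the operator unitarily onto multiplication by $\lambda$ in $L^2(\R;\mu)$, where $\mu$ is the spectral measure, and
\begin{equation}\label{eq:ImG}
 \im G_z(x,x)=\im(z)\int_\R\frac{v_\lambda(x)^2}{|\lambda-z|^2}\,d\mu(\lambda).
\end{equation}

\begin{lemma}\label{lem:trace}
For each of these operators, every bounded interval $I$ and all large $X$ we have, locally uniformly in $F>0$,
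\[
 \int_I\int_X^{2X}v_\lambda(x)^2dx\,d\mu(\lambda)\lesssim X^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $z=\I\eta$ and $B=B_{v_z}$. For large $x$ the interval $[x/2,x]$ is admissible, with $|k|\asymp\sqrt x$ and $\im k\gtrsim\eta/\sqrt x$. So \eqref{eq:ric} gives $|B(x)|\le C/\eta+o(1)$, which is less than $1/4$ once $\eta$ is fixed large enough. Then $-v_z'/v_z=\I k(1-B)/(1+B)$ has imaginary part $\gtrsim\sqrt x$. Since $\im(\psi_z'/\psi_z)>0$, we get
\[
 |G_z(x,x)|=\biggl|\frac{v_z'(x)}{v_z(x)}-\frac{\psi_z'(x)}{\psi_z(x)}\biggr|^{-1}\lesssim x^{-1/2},
\]
and the claim follows from \eqref{eq:ImG}.
\end{proof}

\section{Pr\"ufer variables}

Let $(F,E)$ range over a compact rectangle $I_1\times I_2\subset(0,\infty)\times\R$ and choose $x_0\ge1$ such that $[x_0,\infty)$ is admissible for all these parameters. We take $\phi$ real and from now on abbreviate $R=R_\phi$ and $B=B_\phi$. Note that $|B|=1$ for real parameters. The next lemma splits $\log R$ into an explicit drift and a single oscillatory integral.

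\begin{lemma}\label{lem:pruefer}
For every $\omega$ there is a function $h\in L^1(I_1)$ such that
\[
 \biggl|\log\frac{R(X)}{R(x_0)}-\frac{1}{8F}\int_{x_0}^X\frac{d\chi_2(x)}{x}+\frac12\im\int_{x_0}^X\frac{B}{k}\,d\chi\biggr|\le h(F)
\]
for all $X\ge x_0$ and $(F,E)\in I_1\times I_2$.
\end{lemma}

\begin{proof}
We have $R^2=|A_\phi|^2/k$ and $\phi=A_\phi(1+B)/(2k)$. By \eqref{eq:dA}, at a point mass $x$ the function $\log R$ jumps by
\[
 \log\Bigl|1+\frac{\I\chi(\{x\})}{2k}(1+B)\Bigr|=-\frac{\chi(\{x\})}{2k}\im B+\frac{\chi(\{x\})^2}{8k^2}\re\bigl((1+B)^2\bigr)+O\Bigl(\frac{|\chi(\{x\})|}{k^3}\Bigr).
\]
Adding the continuous part we obtain
\[
 \log\frac{R(X)}{R(x_0)}=-\im\int_{x_0}^X\frac{B}{2k}\,d\chi+\re\int_{x_0}^X\frac{(1+B)^2}{8k^2}\,d\chi_2+\re\int_{x_0}^X\frac{FB}{4k^2}\,dx+O(1).
\]
Since $k^{-2}=(Fx)^{-1}+O(x^{-2})$, it remains to bound $\int_{x_0}^XB^jx^{-1}d\sigma(x)$, where $j=1,2$ and $\sigma$ is either $\chi_2$ or Lebesgue measure.

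Divide each $[2^n,2^{n+1})$ into intervals of equal length $L\asymp2^{n/8}$. On such an interval $[y,y+L)$, equation \eqref{eq:ric} gives
\[
 B(x)=B(y)\E^{2\I\sqrt{Fy}\,(x-y)}+O(y^{-1/4}).
\]
Its contribution is therefore at most
\[
 y^{-1}\bigl|\hat\sigma_y(2j\sqrt{Fy})\bigr|+CLy^{-5/4}, \qquad \hat\sigma_y(\xi)=\int_y^{y+L}\E^{\I\xi x}d\sigma(x),
\]
which does not depend on $E$. With $\delta=cy^{-1/2}$ we have
\[
 \int_{I_1}\bigl|\hat\sigma_y(2j\sqrt{Fy})\bigr|^2dF\lesssim\int_\R|\hat\sigma_y(\xi)|^2\,\frac{\sin^2(\delta\xi)}{\delta\xi^2}\,d\xi\lesssim L,
\]
because the Fourier transform of the Fej\'er kernel is bounded and supported in $[-2\delta,2\delta]$. So the bounds belonging to $[2^n,2^{n+1})$ add up to a function of norm $O(2^{-n/16})$ in $L^1(I_1)$. This is summable in $n$, and the two incomplete intervals at $x_0$ and $X$ contribute $O(1)$.
\end{proof}

\section{Growth of solutions}\label{sec:growth}

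Our next aim is to show that the oscillatory integral in Lemma~\ref{lem:pruefer} is $o(\log X)$ on average. We first separate $B$ from $\chi$ by a small distance. Fix $\ell$ and set
\[
 Z(x)=B(x)\rho(x), \qquad \rho(x)=\frac{1}{\ell k(x)}\int_{x+\ell}^{x+2\ell}\E^{2\I k(x)(t-x)}d\chi(t).
\]
For $t-2\ell<x\le t-\ell$, equation \eqref{eq:ric} shows that
\[
 \frac{B(t)}{k(t)}=\E^{2\I k(x)(t-x)}\frac{B(x)}{k(x)}+O\Bigl(\frac{\ell+p_\ell(t)}{t}\Bigr).
\]
We average over $x$, integrate with respect to $\chi$ and use \eqref{eq:typ}. For typical $\omega$ this gives
\begin{equation}\label{eq:BZ}
 \limsup_{X\to\infty}\frac{1}{\log X}\biggl|\int_{x_0}^X\frac{B}{k}\,d\chi-\int_{x_0}^XZ\,dx\biggr|\le C(\ell+\beta_\ell)
\end{equation}
with $C$ independent of $\ell$. Moreover, uniqueness of $\phi$ implies the covariance relation
\begin{equation}\label{eq:cov}
 Z(x+y;F,E,\omega)=Z(y;F,E+Fx,T_x\omega).
\end{equation}
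The following estimate is the one that a martingale would satisfy.

\begin{proposition}\label{prop:var}
Let $U$ be large and let $w$ be a smooth real function with support in $[U,U^3]$ such that $|w^{(j)}(u)|\le C_ju^{-j}$ for all $j\ge0$. Then for every $E\in\R$
\[
 \EE\int_{I_1}\biggl|\int_\R w(E+Fx)Z(x)\,dx\biggr|^2dF\lesssim1+\int_{\supp(w)}\frac{du}{u},
\]
where the constant depends only on $K$, $\ell$, $I_1$ and the $C_j$.
\end{proposition}

\begin{proof}
Choose a non-negative $\zeta\in C_c^\infty(0,\infty)$ with $F\zeta(F)\ge1$ on $I_1$. We insert this weight, expand the square, and use \eqref{eq:cov} and the invariance of $\EE$. After the substitution $u=E+Fx$, the left-hand side is seen to be at most
\begin{equation}\label{eq:corr}
 2\re\,\EE\int_0^{CU^3}\iint\zeta(F)\,w(u)\,w(u+Fy)\,Z(y)Z(0)^*\,du\,dF\,dy,
\end{equation}
where everything is now evaluated at the energy $u$, so that $q(t)=u+Ft$. Since $|Z|\lesssim u^{-1/2}$, the range $y\le1$ contributes $O(\int_{\supp(w)}u^{-1}du)$. We will show that the range $y\ge1$ contributes $O(1)$ for every $\omega$.

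Let $\tilde f$ be the solution with $\tilde f(0)=1$ and $\tilde f'(0)=-\I k(0)$, and put $\tilde B=B_{\tilde f}$. Then $\tilde B(0)=0$ and $J_{\tilde f}(0)=\re k(0)>0$. For real parameters $B(0)^*=1/B(0)$, and thus
\begin{equation}\label{eq:split}
 Z(y)Z(0)^*=\rho(y)\rho(0)^*\Lambda+\rho(y)\rho(0)^*\tilde B(y)B(0)^*, \qquad \Lambda=\frac{B(y)-\tilde B(y)}{B(0)}.
\end{equation}

{\em The first term.} We fix $F$ and $y$ and continue analytically to $u=\E^{s+\I\tau}$ with $U\le\E^s\le U^3$ and $0\le\tau\le U^{-1/12}$. Then $[0,y]$ is admissible and $J_\phi\ge0$. The identity $B_f-B_{\tilde f}=2\I kW(f,\tilde f)/(A_fA_{\tilde f})$ shows that
\[
 \Lambda=\frac{k(y)A_\phi(0)A_{\tilde f}(0)}{k(0)A_\phi(y)A_{\tilde f}(y)},
\]
so $\Lambda$ is analytic. If we replace $\phi$ by an arbitrary solution $f$, this becomes a rational function of $-f'(0)/f(0)$ without poles in the closed upper half-plane or at infinity. On the real axis $J_f(0)=0$ and hence $|B_f(0)|^{-1}=|\Gamma_f(0)|\le4$. The maximum principle therefore gives $|\Lambda|\le32$.

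On the other hand, $\im k\ge\im(u)/(2|k|)$. If $\im u$ exceeds a suitable constant, then \eqref{eq:diff} and $y\ge1$ give $|\Lambda|\le\exp(-\int_0^y\im k\,dt)$. Together these two bounds show that $|\Lambda|\lesssim\E^{-\im k(0)}$ for all $u$ under consideration. Furthermore, $|\rho(y)|\lesssim1$, and the analytic continuation of $\rho(0)^*$ is $O(\E^{4\ell\im k(0)})$. Since $\ell\le1/8$, the first term in \eqref{eq:split} is $O(\E^{-\im k(0)/2})$.

For $\tau=U^{-1/12}$ we have $\im k(0)\gtrsim U^{5/12}$. All derivatives of the weight $\E^sw(\E^s)w(\E^s+Fy)$ with respect to $s$ are $O(U^3)$ in $L^1$. So Lemma~\ref{lem:shift} shows that the integral over $u$ is $O(U^{-\infty})$, uniformly in $F$ and $y$.

{\em The second term.} Here we fix $u$ and $y$ and continue analytically to $F+\I\tau$ with $0\le\tau\le\eta=u^{-1/12}$. The factor $\rho(0)^*=O(u^{-1/2})$ does not depend on $F$. Since $\im q(t)=\tau t$, the interval $[0,y]$ is admissible, and $\rho(y)$ and $\tilde B(y)$ stay bounded. The continuation of $B(0)^*$ is the conjugate of $B(0)$ at the field $F-\I\tau$. For this field $\im q(t)=\tau|t|$ on $(-\infty,0]$. Hence $J_\phi\ge0$ there by \eqref{eq:Jphi}, and this factor stays bounded as well.

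Now let $\tau=\eta$. At the field $F-\I\eta$ we apply \eqref{eq:ric} on $[-\sqrt u,0]$, where $|e(t,0)|\le\exp(-c\eta t^2/\sqrt u)$, and obtain
\[
 |B(0)|\lesssim u^{-1/4}\eta^{-1/2}.
\]
At the field $F+\I\eta$ we put $b=\eta y/\sqrt{u+y}$. Then $\im k(y)\gtrsim b$ and $|e(t,y)|\le\E^{-cb(y-t)}$ for $0\le t\le y$. The definition of $\rho$ and \eqref{eq:ric} give
\[
 |\rho(y)|\lesssim u^{-1/2}\E^{-cb}, \qquad |\tilde B(y)|\lesssim u^{-1/2}(1+b^{-1}).
\]
All derivatives of $\zeta(F)w(u+Fy)$ with respect to $F$ are bounded. By Lemma~\ref{lem:shift}, the modulus of the integral over $F$ is at most
\[
 Cu^{-7/4}\eta^{-1/2}(1+b^{-1})\E^{-cb}+O(u^{-\infty}).
\]
Splitting at $y=u$, one finds $\int_1^\infty(1+b^{-1})\E^{-cb}dy\lesssim\eta^{-1}\sqrt u\log u$. Integration over $y$ thus leaves $O(u^{-9/8}\log u)$, which is integrable in $u$.
\end{proof}

\begin{corollary}\label{cor:lower}
Almost surely, for almost all $F>0$ and $E\in\R$ we have
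\[
 \int_X^{2X}R(x)^{\pm2}dx\ge X^{1\pm\gamma/2+o(1)}, \qquad X\to\infty.
\]
\end{corollary}

\begin{proof}
All quantities are jointly measurable, so by Fubini's theorem we may fix $E$ and restrict $F$ to $I_1$. Let $\Theta$ be smooth and non-increasing with $\Theta=1$ on $(-\infty,0]$ and $\Theta=0$ on $[1,\infty)$. Set $w_n(u)=\Theta(4\log u-n)$ and
\[
 M_n=\int_{x_0}^\infty w_n(q(x))Z(x)\,dx.
\]
Proposition~\ref{prop:var} gives $\|M_n-M_j\|^2\lesssim n-j$ in $L^2(I_1\times\Omega)$ for large $j$ and $j<n\le2j$. Summing over dyadic blocks we get $\|M_n\|^2\lesssim n$. Consequently,
\[
 \sum_j\frac{1}{j^4}\biggl(\|M_{j^2}\|^2+\sum_{j^2<n<(j+1)^2}\|M_n-M_{j^2}\|^2\biggr)<\infty,
\]
and hence $M_n=o(n)$ for almost all $(F,\omega)$, simultaneously for all $\ell$.

Now $M_n$ is the mean of $X\mapsto\int_{x_0}^XZ\,dx$ with respect to the probability measure $d\pi_n(X)=-dw_n(q(X))$. This measure has density $O(1/X)$ and is supported where $\E^{n/4}\le q(X)\le\E^{(n+1)/4}$. We combine Lemma~\ref{lem:pruefer} with \eqref{eq:typ} and \eqref{eq:BZ}, and let $\ell\to0$, to find
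\[
 \int\log R\,d\pi_n=\Bigl(\frac{\gamma}{4}+o(1)\Bigr)\frac n4.
\]
For large $X$, the interval $[X,2X]$ contains the support of some $\pi_n$. So the claim follows from Jensen's inequality.
\end{proof}

The matching upper bounds come from the resolvent.

\begin{theorem}\label{thm:growth}
Almost surely, the following holds for almost every $F>0$. For almost every $E\in\R$, the Weyl solution of $S$ has a boundary value $\psi_E=\theta_E+m(E+\I0)\phi_E$, and as $X\to\infty$
\begin{equation}\label{eq:growth}
 \int_X^{2X}|\phi_E|^2dx=X^{\frac{1+\gamma}{2}+o(1)}, \qquad \int_X^{2X}|\psi_E|^2dx=X^{\frac{1-\gamma}{2}+o(1)}.
\end{equation}
\end{theorem}

\begin{proof}
Since $G_z(0,0)$ is a Herglotz--Nevanlinna function, $m$ has finite boundary values almost everywhere. From $W(\psi_E,\phi_E)=1$ we get $R_{\psi_E}R_{\phi_E}\ge1$. Hence both lower bounds follow from Corollary~\ref{cor:lower} and Lemma~\ref{lem:loc}.

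Let $\Pi_n$ be multiplication by the characteristic function of $[2^n,2^{n+1})$. The operator $\Pi_n(S-z)^{-1}\Pi_{n+1}$ has rank one and norm $\|\Pi_n\phi_z\|\|\Pi_{n+1}\psi_z\|$. Let $P$ be the spectral projection of $S$ for a bounded open interval $I$. By Lemma~\ref{lem:trace}, the Hilbert--Schmidt norm of $\Pi_nP$ is $O(2^{n/4})$. So Theorem~\ref{thm:weak} shows that
\[
 \|\Pi_nP(S-E-\I0)^{-1}P\Pi_{n+1}\|\le n^22^{n/2}
\]
outside a set of energies of measure $O(n^{-2})$. Moreover, $(1-P)(S-z)^{-1}$ stays bounded as $z\to E\in I$. By the Borel--Cantelli lemma,
\[
 \|\Pi_n\phi_E\|\,\|\Pi_{n+1}\psi_E\|=O(n^22^{n/2})
\]
for almost every $E\in I$. The lower bound for each factor now gives the upper bound for the other.
\end{proof}

\section{Absence of eigenvalues}\label{sec:noev}

Theorem~\ref{thm:growth} says nothing about a null set of energies, and for $\gamma>0$ this is where the spectral measure of $S$ is concentrated. In this section we therefore average with respect to the spectral measure. Fix $\omega$ and let $d\nu_F(\lambda)=\phi_\lambda(0)^2d\mu(\lambda)$ be the measure of the Herglotz--Nevanlinna function $g(z)=G_z(0,0)$. Given a non-negative $\zeta\in C_c^\infty((0,\infty)\times\R)$, we write
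\[
 \av{h}=\iint\zeta(F,E)\,h(F,E)\,d\nu_F(E)\,dF.
\]
With respect to this average, the oscillatory integral in Lemma~\ref{lem:pruefer} is no longer negligible.

\begin{proposition}\label{prop:mean}
For every $\ell$ we have, as $x\to\infty$,
\[
 \Bigl\langle\frac{B(x)}{k(x)}\Bigr\rangle=\frac{\I\chi(\{x\})}{2x}\bigl(\av{F^{-1}}+o(1)\bigr)+O\Bigl(\frac{p_\ell(x)}{x}\Bigr)+O(x^{-3/2}),
\]
where only the constant in the last term depends on $\ell$.
\end{proposition}

\begin{proof}
{\em Truncation.} Put $m_-=-\phi'/\phi$. For a solution $f$ which is independent of $\phi$, put $m_f=f'/f$ and
\[
 g[f]=\frac{\phi(0)f(0)}{W(f,\phi)}=-\frac{1}{m_-(0)+m_f(0)}.
\]
Since $f/W(f,\phi)-\tilde f/W(\tilde f,\phi)$ is a multiple of $\phi$, we have
\begin{equation}\label{eq:gg}
 g[f]-g[\tilde f]=\frac{\phi(0)^2}{\phi(y)^2}\biggl(\frac{1}{m_-(y)+m_{\tilde f}(y)}-\frac{1}{m_-(y)+m_f(y)}\biggr).
\end{equation}
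Now $\im m_-=J_\phi/|\phi|^2$ and $\im m_f=-J_f/|f|^2$. Hence
\begin{equation}\label{eq:gb}
 |g[f]|\le\frac{|\phi(0)|^2}{J_\phi(0)}, \qquad |g[f]-g[\tilde f]|\le\frac{2|\phi(0)|^2}{J_\phi(y)},
\end{equation}
provided that $J_\phi$ is positive and the other fluxes are non-positive at $0$ and at $y$, respectively.

For large $y$, let $f_y$ be the solution with $f_y(y)=1$ and $f_y'(y)=\I k(y)$, and let $g_y=g[f_y]$. Its flux at $y$ is $-\re k(y)<0$. For real $F$, the function $g_y$ is a Herglotz--Nevanlinna function of $E$. It is analytic near the support of $\zeta$, since for real parameters $\phi$ is real and $f_y$ has non-zero flux. We also have $g=g[\psi_z]$. By \eqref{eq:gb} and Lemma~\ref{lem:J}, $g_y\to g$ for $0<\im E\le1$, with bounds which are locally uniform in $(F,E)$. Hence the associated measures converge vaguely and have locally uniformly bounded mass, so that
\begin{equation}\label{eq:vague}
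 \av{h}_y:=\frac1\pi\iint\zeta\,h\,\im(g_y)\,dE\,dF\to\av{h}, \qquad y\to\infty,
\end{equation}
for every continuous function $h$.

{\em Decomposition.} Let $N>x+1$ and $\Gamma=\Gamma_{f_N}$. From now on $k$, $B$, $\Gamma$, $A_\phi$, $m_-$ and $m_{f_N}$ are evaluated at $x$. For real parameters we use \eqref{eq:gg} at the point $x$ with $\tilde f=f^*$, once for $f=f_x$ and once for $f=f_N$. This gives
\[
 \im g_x=\frac{k\phi(0)^2}{|A_\phi|^2}, \qquad \im g_N=\frac{1-|\Gamma|^2}{|1-B\Gamma|^2}\,\im g_x,
\]
where zeros of $\phi(x)$ are covered by continuity. Because $|B|=1$, the quotient in the second formula equals $(1-B\Gamma)^{-1}+(B\Gamma)^*(1-(B\Gamma)^*)^{-1}$. Therefore,
\begin{equation}\label{eq:dec}
 B\im g_N=\Gamma^*\im g_x+Q+(\Gamma^2Q)^*,
\end{equation}
where
\[
 Q=\frac{k\phi(0)^2}{A_\phi^2\,(1-B\Gamma)}=\frac{\phi(0)^2}{2\phi(x)^2}\biggl(\frac{\I B}{m_-+m_{f_N}}+\frac{1}{k-\I m_-}\biggr).
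\]
We further split $\Gamma=\Gamma_0+\Delta$ with $\Gamma_0=\Gamma_{f_{x+\ell}}(x)$ and write, with $y=x^{1/4}$,
\begin{equation}\label{eq:dec2}
 2\I\,\Delta\im g_x=g_x\Delta-(g_x-g_y)^*\Delta-g_y^*\Delta.
\end{equation}

{\em Contour shifts.} We claim that $Q$, $\Gamma^2Q$ and the three terms on the right-hand side of \eqref{eq:dec2} all give $O(x^{-\infty})$ when integrated against $\zeta k^{-1}dE\,dF$, uniformly in $N$. In each case we apply Lemma~\ref{lem:shift} with $\eta=x^{-1/16}$ on a family of parallel lines in the $(F,E)$-plane. It suffices to find a direction in which the term continues analytically, is $O(1/\tau)$ at height $\tau\le\eta$, and is $O(x^{-\infty})$ at height $\eta$. In all four directions below, $\im q\ge0$ on $[x,N]$ and $[x,x+\ell]$ is admissible. Thus Lemma~\ref{lem:ric} shows that $\Gamma$ and $\Delta$ are analytic with
\[
 |\Gamma|\le4, \qquad |\Delta|\lesssim\E^{-2\ell\im k}.
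\]
\begin{enumerate}
\item For $Q$ and $\Gamma^2Q$ we pass to $(F,E+\I\tau)$. The first formula for $Q$ is analytic up to the real axis, since $B\Gamma=1$ would mean $W(f_N,\phi)=0$. Both denominators inside the brackets of the second formula have modulus at least $\im m_-$. Hence $|Q|\lesssim|\phi(0)|^2/J_\phi(x)\lesssim\tau^{-1}\E^{-c\tau\sqrt x}$ by Lemma~\ref{lem:J}.
\item For $g_x\Delta$ we pass to $(F+\I c_0\tau,E+\I\tau)$. Here $\im q\ge0$ on $[0,\infty)$, so $|g_x|\lesssim1/\tau$ by \eqref{eq:gb} and Lemma~\ref{lem:J}. Moreover, $\im k\gtrsim\tau\sqrt x$.
\item For $(g_x-g_y)^*\Delta$ we pass to $(F+\I\tau/x,E-\I\tau)$. The continuation of the first factor is the conjugate of $g_x-g_y$ at $(F-\I\tau/x,E+\I\tau)$. At these parameters $\im q(t)=\tau(1-t/x)\ge0$ on $[0,x]$. Hence \eqref{eq:gb} and Lemma~\ref{lem:J} bound this factor by $C\tau^{-1}\E^{-c\tau x^{1/8}}$.
\item For $g_y^*\Delta$ we pass to $(F+\I\tau/y,E-\I\tau)$. At the conjugate parameters $\im q\ge0$ on $[0,y]$, so the first factor is $O(1/\tau)$. For the second factor we have $\im q(x)=\tau(x/y-1)$ and thus $\im k\gtrsim\tau x^{1/4}$.
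\end{enumerate}
This proves the claim.

{\em The main term.} Letting $N\to\infty$, we infer from \eqref{eq:vague}, \eqref{eq:dec} and \eqref{eq:dec2} that
\[
 \av{B/k}=\av{\Gamma_0^*/k}_x+O(x^{-\infty}).
\]
The function $\Gamma_{f_{x+\ell}}$ vanishes at $x+\ell$, so by \eqref{eq:ric2} it is $O(1/k)$ on $[x,x+\ell]$. Inserting this into \eqref{eq:ric2} once more gives
\[
 \Gamma_0=-\frac{\I\chi(\{x\})}{2k}+O\Bigl(\frac{p_\ell(x)}{k}+\frac{1}{k^2}\Bigr).
\]
It remains to use $k^2=Fx+O(1)$ and \eqref{eq:vague} with $h=F^{-1}$.
\end{proof}

\begin{theorem}\label{thm:noev}
If $\omega$ is typical, then $S$ has no eigenvalues for almost every $F>F_c$.
\end{theorem}

\begin{proof}
Choose $x_0$ for a rectangle containing $\supp(\zeta)$ and set $r=R/R(x_0)$. We average Lemma~\ref{lem:pruefer}. The error stays bounded because $h$ depends only on $F$ and the $\nu_F$ have locally uniformly bounded mass. By \eqref{eq:typ}, the drift contributes $(\frac14\av{\gamma}+o(1))\log X$. By Proposition~\ref{prop:mean}, the oscillatory integral contributes $(-\frac12\av{\gamma}+O(\beta_\ell)+o(1))\log X$. As $\ell$ is arbitrary,
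\begin{equation}\label{eq:meandecay}
 \lim_{X\to\infty}\frac{\av{\log r(X)}}{\log X}=-\frac{\av{\gamma}}{4}.
\end{equation}
Now introduce
\[
 Y_X=-\frac{4}{X\log X}\int_X^{2X}\log r\,dx, \qquad D_X=\frac1X\int_X^{2X}r^2dx.
\]
Then $\av{Y_X}\to\av{\gamma}$ by \eqref{eq:meandecay}. Since $\phi(0)^2\lesssim R(x_0)^2$ on $\supp(\zeta)$, Lemmas~\ref{lem:loc} and~\ref{lem:trace} give $\av{D_X}\lesssim1$. Furthermore, Jensen's inequality shows that
\[
 Y_X\ge-\frac{2\log D_X}{\log X}\ge-\frac{2D_X}{\log X}.
\]
Let $\Sigma$ be the Borel set of all $(F,E)$ for which $\phi\in L^2(\R)$. On $\Sigma$ we have $D_X=O(X^{-1/2})$ by Lemma~\ref{lem:loc}, and thus $\liminf Y_X\ge1$. Fatou's lemma, applied to $Y_X+2D_X/\log X\ge0$, yields $\av{\mathbf 1_\Sigma}\le\av{\gamma}$.

This holds for every $\zeta$, so $\mathbf 1_\Sigma\le\gamma$ almost everywhere with respect to $d\nu_F\,dF$. Hence $\nu_F$ has no point masses for almost every $F>F_c$, which means that every eigenfunction vanishes at $0$. We apply this to $T_x\omega$ for all rational $x$. For almost every $F>F_c$, an eigenfunction would then vanish on $\mathbb Q$, which is impossible.
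\end{proof}

\section{Spectral transition}

Let $m_a=\psi_z'(a)/\psi_z(a)$ and $\mu_a$ be the Weyl function and the spectral measure of $S_a$, and let $\nu^\kappa$ be the measure $\nu_F$ formed with $S^\kappa$ in place of $S$. The first part of the next lemma rests on the relation between the mean of the Weyl function and the rotation number (cf.\ \cite{jm}). The second part is the usual spectral averaging \cite{sw}.

\begin{lemma}\label{lem:aver}
Fix $F>0$, $\omega$ and a Borel set $N$ of Lebesgue measure zero. Then $\mu_a(N)=0$ for almost every $a$ and $\nu^\kappa(N)=0$ for almost every $\kappa$.
\end{lemma}

\begin{proof}
Let $z$ and $a$ range over bounded subsets of the upper half-plane and of $\R$, respectively. Let $v_z$ be the solution with $v_z(a)=0$ and $v_z'(a)=1$. There is a $\delta>0$ such that $|\arg v_z(b)|<\pi/4$ for $a<b\le a+\delta$. Evaluating $W(\psi_z,v_z)$ at $a$ and at $b$ gives
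\[
 \exp\biggl(-\int_a^bm_t(z)\,dt\biggr)=\frac{\psi_z(a)}{\psi_z(b)}=v_z(b)\biggl(\frac{v_z'(b)}{v_z(b)}-m_b(z)\biggr),
\]
and the last factor lies in the lower half-plane. Hence the continuous function $b\mapsto\int_a^b\im m_t(z)\,dt$, which starts at zero, never reaches $5\pi/4$. Since
\begin{equation}\label{eq:mum}
 \mu_t([\lambda-\eps,\lambda+\eps])\le2\eps\im m_t(\lambda+\I\eps),
\end{equation}
the measure $\int_a^{a+\delta}\mu_t\,dt$ has a bounded density on the range of energies in question. This proves the first claim. The second follows in the same way, because the Green function of $S^\kappa$ at the origin is $g^\kappa=(g^{-1}+\kappa)^{-1}$ and $\int_\R\im g^\kappa\,d\kappa=\pi$.
\end{proof}

We are now ready for our main result. A measure is said to have exact Hausdorff dimension $d$ if it is concentrated on a set of dimension $d$ and vanishes on all Borel sets of smaller dimension.

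\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp} and $F_c>0$. Almost surely, the following holds for almost every $F>0$.
\begin{enumerate}
\item The spectra of $S$ and of all $S_a$ are equal to $\R$ and purely singular.
\item If $F>F_c$, then $S$ has purely singular continuous spectrum. For almost every $a$ the same is true for $S_a$, and $\mu_a$ has exact Hausdorff dimension $1-F_c/F$.
\item If $F<F_c$, then for almost every $a$ the operator $S_a$ has dense pure point spectrum, and each of its eigenfunctions satisfies
\[
 \int_X^\infty|f|^2dx=X^{\frac12-\frac{F_c}{2F}+o(1)}.
\]
Moreover, $S^\kappa$ has dense pure point spectrum for almost every $\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\omega$ and $F$ for which the conclusions of Theorems~\ref{thm:growth} and~\ref{thm:noev} hold, and let $N$ be a Borel null set outside of which \eqref{eq:growth} is valid.

Let $E\notin N$ and let $h$ be a smooth function which is supported in $[1,8]$ and equal to one on $[2,4]$. For large $X$, the function $f=h(\cdot/X)\phi_E$ lies in the domain of each of our operators. Lemma~\ref{lem:loc} and \eqref{eq:growth} give $\|(S-E)f\|\le X^{-1/2+o(1)}\|f\|$. Hence all spectra are equal to $\R$.

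For each of the operators, Lemma~\ref{lem:trace} implies that
\[
 \sum_n n^{-2}2^{-n/2}\int_{2^n}^{2^{n+1}}v_\lambda^2\,dx<\infty
\]
for $\mu$-almost all $\lambda$, where the sum runs over large $n$. Since $\gamma>0$, a comparison with \eqref{eq:growth} shows that
\begin{equation}\label{eq:sub}
 v_\lambda\text{ is a multiple of }\psi_\lambda\text{ near }\infty\text{ for $\mu$-almost all }\lambda\notin N,
\end{equation}
where $\psi_\lambda$ is the solution from Theorem~\ref{thm:growth}. For $S$ no $\lambda\notin N$ has this property, so $\mu$ is concentrated on $N$. For $S_a$ the property means that $\psi_\lambda(a)=0$. Then the Green function of $S$ satisfies $G_{\lambda+\I0}(a,a)=0$, which happens only on a null set. This proves~(1), and together with Theorem~\ref{thm:noev} also the claim about $S$ in~(2).

By Lemma~\ref{lem:aver} we have $\mu_a(N)=0$ for almost every $a$. For such $a$, \eqref{eq:sub} and \eqref{eq:growth} show that $\mu_a$-almost every $\lambda$ is an eigenvalue if $\gamma>1$, and that there are no eigenvalues if $\gamma<1$. All eigenvalues lie outside of $N$, which gives the decay in~(3). The same argument applies to $S^\kappa$ whenever $\nu^\kappa(N)=0$. Indeed, its spectral measure is equivalent to $\nu^\kappa$ outside the discrete set where $v_\lambda(0)=0$.

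It remains to find the dimension of $\mu_a$ when $\gamma<1$. Here we repeat the argument of \cite{jl}. Let $\theta_\lambda$, $v_\lambda$ be the fundamental system belonging to $m_a$ and let $\|\cdot\|_X$ be the norm in $L^2(a,X)$. For $\mu_a$-almost every $\lambda$,
\[
 \|v_\lambda\|_X^2=X^{\frac{1-\gamma}{2}+o(1)}, \qquad \|\theta_\lambda\|_X^2=X^{\frac{1+\gamma}{2}+o(1)}.
\]
Given $z=\lambda+\I\eps$, define $X$ by $2\eps\|\theta_\lambda\|_X\|v_\lambda\|_X=1$. Variation of constants and the Cauchy--Schwarz inequality give
\[
 \|\theta_\lambda+m_a(z)v_\lambda\|_X^2\le4\|\theta_z+m_a(z)v_z\|_X^2\le\frac{4\im m_a(z)}{\eps}\le8|m_a(z)|\,\|\theta_\lambda\|_X\|v_\lambda\|_X.
\]
It follows that $|m_a(\lambda+\I\eps)|\asymp\|\theta_\lambda\|_X/\|v_\lambda\|_X=\eps^{-\gamma+o(1)}$. By \eqref{eq:mum},
\[
 \liminf_{\eps\downarrow0}\frac{\log\mu_a([\lambda-\eps,\lambda+\eps])}{\log\eps}\ge1-\gamma.
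\]
If this inequality were strict, then $\mu_a([\lambda-\eps,\lambda+\eps])=O(\eps^d)$ for some $d\in(1-\gamma,1)$. A dyadic decomposition of the integral representation of $m_a$ would give $m_a(\lambda+\I\eps)=O(\eps^{d-1})$, which is a contradiction. So the lower local dimension of $\mu_a$ equals $1-\gamma$ almost everywhere, and this implies the claim.
\end{proof}

We conclude with the case of point interactions on a lattice.

\begin{corollary}
Let $\chi=\sum_{n\in\Z}\alpha_n\delta_n$, where $(\alpha_n)$ is a bounded, stationary, ergodic sequence of real numbers which is not almost surely zero. Then the conclusions of Theorem~\ref{thm:main} hold with $F_c=\EE(\alpha_0^2)/2$. In particular, they hold for the Kronig--Penney model \eqref{eq:kp} with $F_c=\alpha^2/2$, for every $\alpha\ne0$ and almost every $F>0$.
\end{corollary}

\begin{proof}
Shifting $\chi$ by an independent amount which is uniformly distributed in $[0,1)$ gives a family as in Hypothesis~\ref{hyp}. A translation merely shifts the energy, so the conclusions of Theorems~\ref{thm:growth} and~\ref{thm:noev} carry over to the unshifted measure (use Lemma~\ref{lem:loc} to adjust the intervals in \eqref{eq:growth}). Nothing else about $\omega$ and $F$ was used in the proof of Theorem~\ref{thm:main}.
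\end{proof}

\appendix

\section{Boundary values of analytic functions}

This appendix contains two known tools. The first is the usual device of almost analytic extension, which allows one to shift a contour in the presence of a smooth weight.

\begin{lemma}\label{lem:shift}
Let $\zeta$ be a smooth function with support in a compact interval $I$ and let $0<\eta\le1$. Suppose that $H$ is analytic near $I+\I[0,\eta]$ and satisfies $|H(s+\I\tau)|\le M/\tau$ there. Then for every $p\in\N$
\[
 \biggl|\int_I\zeta H\,ds\biggr|\le\Bigl(M\eta^p+\sup_{s\in I}|H(s+\I\eta)|\Bigr)\sum_{j=0}^{p+1}\|\zeta^{(j)}\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Set
\[
 \Phi(\tau)=\sum_{j=0}^p\frac{(\I\tau)^j}{j!}\int_I\zeta^{(j)}(s)H(s+\I\tau)\,ds.
\]
Since $\partial_\tau H=\I\partial_sH$, an integration by parts turns the derivative into a telescoping sum,
\[
 \Phi'(\tau)=-\I\,\frac{(\I\tau)^p}{p!}\int_I\zeta^{(p+1)}(s)H(s+\I\tau)\,ds.
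\]
Now use $|\Phi(0)|\le|\Phi(\eta)|+\int_0^\eta|\Phi'|\,d\tau$.
\end{proof}

The second is the weak type estimate from \cite[Section~3 and Appendix~C]{aenss}, where it is proved for maximally dissipative operators.

\begin{theorem}\label{thm:weak}
Let $S$ be a self-adjoint operator and let $K_1$, $K_2$ be Hilbert--Schmidt operators in a separable Hilbert space. Then the boundary value $K_1(S-E-\I0)^{-1}K_2$ exists for almost every $E\in\R$, and there is an absolute constant $C$ such that for all $t>0$
\[
 \bigl|\{E\in\R\,|\,\|K_1(S-E-\I0)^{-1}K_2\|_{\mathrm{HS}}>t\}\bigr|\le\frac{C}{t}\|K_1\|_{\mathrm{HS}}\|K_2\|_{\mathrm{HS}}.
\]
\end{theorem}

\end{document}
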